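\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\title{Exponential Dynamical Localization for Singular Potentials on the Bethe Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Cau}{\operatorname{Cau}}

\begin{document}
\maketitle

\section{Abstract}

We prove Anderson localization on the Bethe lattice for i.i.d.\ potentials with no regularity, including Bernoulli potentials. For every compactly supported single-site distribution other than a point mass, the fractional moment condition known from the regular theory implies pure point spectrum and exponential dynamical localization in expectation (EDL). We then verify this condition near a spectral edge whenever an explicit inequality holds, and on the whole spectrum for sufficiently spread out distributions, which may be discrete. Independence of the branches of the tree takes the place of averaging over a single site.

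\section{Introduction}

Let $K\ge2$ and let $\B$ be the regular tree of degree $K+1$, with a distinguished vertex $0$. We study the operator
\[
(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x)
\]
on $\ell^2(\B)$. The $V_x$ are i.i.d.\ with law $\nu$. Throughout, $\nu$ is supported in $[-M,M]$, where $M\geq 2$, and is not a point mass. Almost surely, the spectrum is $\operatorname{supp}\nu+[-2\sqrt K,2\sqrt K]$.

Spectral localization on an interval $I$ means that the spectrum in $I$ is almost surely pure point. Since spheres grow exponentially, the corresponding dynamical notion must involve a sum over the sphere. With $P_I$ the spectral projection, we say that $H$ has EDL on $I$ if for some $C,\alpha>0$ and all $n$,
\[
\sum_{d(0,x)=n}\E\Big[\sup_{t\in\R}|\langle\delta_x,P_Ie^{-itH}\delta_0\rangle|\Big]\le Ce^{-\alpha n}.
\]

The model goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}. Klein \cite{Kl} proved that it has absolutely continuous spectrum at weak disorder, and localization was proved by the fractional moment method in \cite{AM,Ai}. To state the condition produced by that method, let $\T$ be the tree with root $o$ in which every vertex has $K$ children. Write $|x|=d(o,x)$, and let $G$ be the Green's function of the same model on $\T$. The condition is that for some $s,\theta\in(0,1)$, $\eta_0\in(0,1]$ and $C_0<\infty$,
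\begin{equation}\label{FM}
\sum_{|x|=n}\E|G(o,x;E+i\eta)|^s\le C_0\theta^n
\qquad(n\ge0,\ E\in I,\ 0<\eta\le\eta_0).
\end{equation}
For a class of regular distributions, Aizenman and Warzel \cite{AW} showed that exponential growth of these sums, persisting as $s\uparrow1$, leads instead to absolutely continuous spectrum. Thus \eqref{FM} is the natural description of the localized phase. Aggarwal and Lopatto \cite{AL} have used this dichotomy to locate mobility edges.

All of these localization results assume regularity of $\nu$. It is needed once to prove \eqref{FM} and again to draw spectral conclusions from it. Bernoulli potentials have been treated on $\mathbb Z$ \cite{CKM,SVW}, and near the spectral edge on $\R^d$ \cite{BK}, on $\mathbb Z^2$ \cite{DS}, on $\mathbb Z^3$ \cite{LZ} and recently on every $\mathbb Z^d$ \cite{LLZ}. Discrete distributions with many values are treated in \cite{Im}. The multidimensional proofs are multi-scale arguments which rely on polynomial volume growth. On trees, localization with singular disorder is known for radial models, which reduce to one dimension \cite{DFS}. For slightly supercritical percolation on $\B$, Becker and Oltman \cite{BO} exclude absolutely continuous spectrum but do not obtain pure point spectrum. To our knowledge, localization on $\B$ has not been proved at any energy for an i.i.d.\ potential whose law has an atom.

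A related argument is Rangamani's proof of EDL for random word models \cite{Ra}, which develops \cite{JZ,GZ}. There, large deviations for products over independent words, taken at random scales, replace single-site regularity. The energies which are bad for one interval form a set of small Lebesgue measure, and the eigenvalues of an independent interval avoid that set. We use a version of this last step with branches in place of intervals. The side branches along a path play the role of the words.

Two new difficulties arise. First, a branch has infinite volume, so its eigenvalues cannot be handled by a union bound. We weight energies by the spectral measure instead, and prove that a set determined by one branch has expected spectral measure at most a constant times its Lebesgue measure (Lemma \ref{avg}). No exponential factor is lost, which is why we reach the full range \eqref{FM}. Second, the transfer matrices of the words are unbounded and their law is not known in advance. We control them by a recursion in which two independent branches square the probability of a bad event (Lemma \ref{two}).

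\begin{thm}\label{pp}
If \eqref{FM} holds on a bounded open interval $I$, then almost surely the spectrum of $H$ in $I$ is pure point.
\end{thm}

\begin{thm}\label{edl}
Under the same assumption, $H$ has EDL on $I$ with $e^{-\alpha}=\theta$. Almost surely, the range of $P_I$ has an orthonormal basis of eigenfunctions satisfying $\sum_xe^{c\,d(0,x)}|\psi(x)|<\infty$ for all $c<\alpha$.
\end{thm}

These criteria lead to our main result.

\begin{thm}\label{main}
Condition \eqref{FM}, and hence pure point spectrum and EDL, holds in the following cases.
\begin{enumerate}
\item[(a)] On a neighborhood of the spectral edge $E_0=v_--2\sqrt K$, where $v_-=\min\operatorname{supp}\nu$, provided $\sum_{|x|=n}\E\,G(o,x;E_0)$ decays exponentially in $n$. This is so whenever
\begin{equation}\label{edge}
K\int\frac{d\nu(v)}{v-v_-+\sqrt K}<1.
\end{equation}
\item[(b)] On the entire spectrum, provided
\[
\kappa:=\sup_{y\in\R}\nu([y-1,y+1])\le c_K(\log M)^{-4},
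\]
where $c_K>0$ depends only on $K$.
\end{enumerate}
\end{thm}

The upper edge is covered by the symmetry $V\mapsto-V$. For the Bernoulli law $\nu=p\delta_0+(1-p)\delta_\lambda$ with $\lambda>0$, condition \eqref{edge} reads
\[
p\sqrt K+\frac{(1-p)K}{\lambda+\sqrt K}<1.
\]
For example, the symmetric Bernoulli model on the tree of degree three is localized near both ends of its spectrum for every $\lambda>2$. Part (b) applies to the uniform distribution on $\{1,\dots,N\}$ for large $N$.

\begin{rmk}
A restriction in (a) is to be expected, since for regular laws at weak disorder the absolutely continuous spectrum reaches the edge \cite{AW2}. We do not prove a converse to Theorem \ref{pp} for singular laws. Both phases do occur in the Bernoulli model, however. If $\lambda>K-\sqrt K$ is fixed and $p$ is small, then (a) applies, while \cite[Theorem 4 and Corollary 5]{AB} give purely absolutely continuous spectrum near $\lambda$.
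\end{rmk}

Section \ref{sec:pre} sets up a real-valued version of the tree recursion. Section \ref{sec:ld} proves the large deviation estimates, and Section \ref{sec:lem} turns them into the averaging estimate. Theorems \ref{pp}, \ref{edl} and \ref{main} are proved in Sections \ref{sec:pp}, \ref{sec:edl} and \ref{sec:ex}, respectively.

\section{Preliminaries}\label{sec:pre}

\subsection{Model Set-up}

Let $z=E+i\eta$ with $0<\eta\le1$. For $x\in\T$, let $\Gamma_x(z)$ be the diagonal Green's function at $x$ of the subtree formed by $x$ and its descendants, and put $\Gamma=\Gamma_o$. The resolvent identity gives
\begin{equation}\label{rec}
\Gamma_x=\Big(V_x-z-\sum_{y\text{ child of }x}\Gamma_y\Big)^{-1},
\qquad G(o,x;z)=\prod_{y\in[o,x]}\Gamma_y .
\end{equation}
Removing $0$ from $\B$ leaves $K+1$ independent copies of $\T$, which we call \emph{branches}. Denote their roots by $o_i$ and their Green's functions by $G_i$, and put $\Gamma_i=G_i(o_i,o_i)$. For $x$ in branch $i$,
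\begin{equation}\label{root}
G^\B(0,0;z)=\Big(V_0-z-\sum_j\Gamma_j\Big)^{-1},
\qquad G^\B(0,x;z)=G^\B(0,0;z)\,G_i(o_i,x;z).
\end{equation}
We write $\sigma_x$ for the spectral measure of $H$ at $\delta_x$.

\subsection{Basic Definitions and Notations}

For $\im w>0$, let $\Cau(w)$ be the law of $\operatorname{Re}w+\xi\im w$, where $\xi$ is a standard Cauchy variable. We have $\Cau(w)*\Cau(w')=\Cau(w+w')$, and $t\mapsto-1/t$ carries $\Cau(w)$ to $\Cau(-1/w)$. Define the probability measure
\[
\mu_z=\E\Cau(\Gamma(z)).
\]
Its characteristic function at $t>0$ is $\E e^{it\Gamma(z)}$, the quantity studied in \cite{AK}.

Put $U=V-E-\eta\xi$, with $V\sim\nu$ independent of $\xi$. By \eqref{rec}, if $W_1,\dots,W_K$ have law $\mu_z$ and are independent of each other and of $U$, then $(U-\sum W_i)^{-1}$ also has law $\mu_z$. Kolmogorov's theorem therefore provides real variables $(U_x,W_x)_{x\in\T}$ such that the $U_x$ are i.i.d.\ copies of $U$, each $W_x$ has law $\mu_z$, and
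\begin{equation}\label{real}
W_x=\Big(U_x-\sum_{y\text{ child of }x}W_y\Big)^{-1}.
\end{equation}
Disjoint subtrees carry independent copies of this process, independent also of the variables $V,\xi$ outside them. We put $W=W_o$, $Z=1/W$, and
\[
q(u)=\PP[|W|\ge e^u],\qquad
\omega(u)=\sup_{y\in\R}\PP[|Z-y|\le e^{-u}].
\]
Both functions are nonincreasing, and $q\le\omega$.

\subsection{Transfer Matrices}

Along a ray $o=y_0,y_1,\dots$, let $X_k$ be $U_{y_k}$ minus the sum of $W_y$ over the $K-1$ children of $y_k$ other than $y_{k+1}$. The $X_k$ are i.i.d., and $X$ denotes a variable with their law. Put
\[
g_x=\begin{pmatrix}0&1\\-1&x\end{pmatrix},\qquad S_k=g_{X_0}\cdots g_{X_{k-1}}.
\]
Matrices act on $\R\cup\{\infty\}$ by M\"obius maps, so $g_x(w)=1/(x-w)$. Then $W=S_k(W_{y_k})$, and $W_{y_k}$ is independent of $X_0,\dots,X_{k-1}$. Consequently, for any finite stopping time $\tau$ of this sequence of products,
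\begin{equation}\label{stop}
W=S_\tau(W'),\qquad W'\sim\mu_z\text{ independent of }S_\tau .
\end{equation}
Let $\hat w$ be the unit column vector in the direction $(w,1)^T$. If $h\in SL(2,\R)$ has bottom row $v$, then
\begin{equation}\label{diff}
|h(w)-h(w')|=\frac{|\hat w\wedge\hat w'|}{|v\hat w|\,|v\hat w'|}.
\end{equation}

\section{Large Deviation Theorems}\label{sec:ld}

We first need a lower bound on matrix products that allows an arbitrary background. The method is that of Shubin, Vakilian and Wolff \cite{SVW}. We include a proof of the form we use.

\begin{lem}\label{svw}
There is $\beta=\beta(\nu)<1$, with $\beta\le2\sqrt\kappa$, such that for i.i.d.\ $V_1,\dots,V_n\sim\nu$, all real $b_1,\dots,b_n$ and all $h,h'\in SL(2,\R)$,
\[
\E\|h\,g_{V_1+b_1}\cdots g_{V_n+b_n}h'\|^{-1}\le\beta^{\lfloor n/2\rfloor}.
\]
\end{lem}

\begin{proof}
Consider the unitary representation $\rho(g)f=|(g^{-1})'|^{1/2}f\circ g^{-1}$ on $L^2(\R)$ and the unit vector $\phi(w)=(\pi(1+w^2))^{-1/2}$. Since $\rho(g)\phi(w)=\phi(w)/|g^{-1}\hat w|$, we have $\|g\|^{-1}\le\langle\phi,\rho(g)\phi\rangle$. Also $\E\rho(g_{V+b})=JA_b$, where
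\[
Jf(w)=|w|^{-1}f(-1/w),\qquad A_bf(w)=\E f(w+V+b).
\]
The stated inequality thus holds with $\beta=\sup_{b,b'}\|A_bJA_{b'}\|$.

Let $\chi$ be the indicator of $[-1,1]$, so that $(1-\chi)J=J\chi$. By Cauchy--Schwarz, $\|A_b\chi\|\le\sqrt\kappa$, and likewise $\|\chi A_{b'}\|\le\sqrt\kappa$. Hence $\beta\le2\sqrt\kappa$.

To see that $\beta<1$, put
\[
\Delta(f)^2=\|f\|^2-\|A_bf\|^2=\tfrac12\E\|f-f(\cdot+V_1-V_2)\|^2.
\]
Choose $a>0$ with $\PP[|V_1-V_2|\ge a]\ge a$. For each $f$ there is $r$ with $|r|\ge a$ and $\|f-f(\cdot+r)\|^2\le2\Delta(f)^2/a$. For $k=\lceil2/a\rceil$, one of the translates of $[-1,1]$ by $0,kr,-kr$ carries at most a third of $\|f\|^2$. Therefore
\[
\|\chi f\|\le\|f\|/\sqrt3+C_a\Delta(f).
\]
Let $\|f\|=1$, $f_1=A_{b'}f$ and $f_2=A_bJf_1$. Apply the last inequality to $f_1$ and to $Jf_1$. Since $\Delta(f_1)\le\Delta(f)$ and $\Delta(f)^2+\Delta(Jf_1)^2=1-\|f_2\|^2$, we obtain
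\[
\|f_1\|\le\sqrt{2/3}\,\|f_1\|+C_a(1-\|f_2\|^2)^{1/2}.
\]
As $\|f_2\|\le\|f_1\|$, this bounds $\|f_2\|$ away from $1$.
\end{proof}

The next lemma says that a very precise resonance is unlikely unless two independent branches both contain an unusually large word.

\begin{lem}\label{two}
If $n\ge3$ and $e^u\ge M+|E|+K+3$, then
\[
\omega(12nu)\le C_K\,nu\,\beta^{\lfloor(n-1)/2\rfloor}+C_K\,n^2\big(q(u)+e^{-u}\big)^2,
\]
where $C_K$ depends only on $K$.
\end{lem}

\begin{proof}
Put $R=e^u$ and $\Lambda=R^{2(n+1)}$, and fix $y\in\R$. For $i=1,2$, take a ray through the $i$th child of $o$. Let $\mathcal B_i$ be the event that, for some $1\le k\le n$, either $|\xi_{y_k}|\ge R$, or $|W_x|\ge R$ with $x$ equal to $y_k$ or to a child of $y_k$. The two events are independent, and each has probability at most $(Kn+1)q(u)+ne^{-u}$. This accounts for the second term. Since $e^{-12nu}\le\Lambda^{-3}$, it remains to estimate the probability of $\{|Z-y|\le\Lambda^{-3}\}\setminus\mathcal B_i$.

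Along the $i$th ray, put
\[
T=g_{X_0-y}\,g_{X_1}\cdots g_{X_{n-1}}\,g_{1/W_{y_n}}.
\]
On the event in question, $|X_0-y|=|Z-y+W_{y_1}|\le R+1$, and the other subscripts have modulus at most $(K+2)R$. Hence $\|T\|\le\Lambda$. Moreover $T_{12}/T_{22}=T(0)=1/(Z-y)$, so $|T_{22}|\le1/(2\Lambda)$. From $\det T=1$ we get
\[
\tfrac12\le|T_{12}T_{21}|\le\tfrac32,\qquad \tfrac1{2\Lambda}\le|T_{12}|\le\Lambda .
\]
Choose the integer $j$ with $2^j\le|T_{12}|<2^{j+1}$, and define $a,b>0$ by $ab=1/\Lambda$ and $b/a=2^j$. The entries of
\[
\operatorname{diag}(a,1/a)\;T\;\operatorname{diag}(b,1/b)
\]
are bounded by $1,2,\frac32,\frac12$, so this matrix has norm at most $3$.

There are at most $Cnu$ possible values of $j$. For each fixed value, the variables $V_{y_1},\dots,V_{y_{n-1}}$ are independent of the two outer factors of $T$ and of the differences $X_k-V_{y_k}$. By Lemma \ref{svw} and Markov's inequality, the norm is at most $3$ with probability at most $3\beta^{\lfloor(n-1)/2\rfloor}$. Summing over $j$ and $i$ finishes the proof.
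\end{proof}

Choose $u_*$ so large that, for $u\ge u_*$ and $n=\lfloor u^{1/10}\rfloor$, we have $n\ge3$, $12nu\le u^{6/5}$, $e^{-u}\le u^{-4}$ and
\[
C_Knu\beta^{\lfloor(n-1)/2\rfloor}+4C_Kn^2u^{-8}\le u^{-24/5}.
\]
This choice depends only on $K$ and on an upper bound, less than one, for $\beta$.

\begin{defn}
Fix a bounded interval $I$. A number $u_0\ge u_*$ is \emph{admissible} if $e^{u_0}\ge M+\sup_{E\in I}|E|+K+3$. Given such a number, we call $z=E+i\eta$ \emph{tame} if $E\in I$, $0<\eta\le1$ and $q(u_0)\le u_0^{-4}$.
\end{defn}

From here through Lemma \ref{dens}, $z$ is tame. Constants may depend on $K,\nu,I,u_0$, but not on $z$.

\begin{lem}\label{tails}
For every $u\ge1$ and every unit row vector $v$,
\[
\PP[|X|\ge e^u]+\PP[|Z|\ge e^u]+\PP[|v\hat W|\le e^{-u}]\le Cu^{-3}.
\]
\end{lem}

\begin{proof}
Put $u_{k+1}=u_k^{6/5}$. Lemma \ref{two} and $q\le\omega$ give $\omega(u_k)\le u_k^{-4}$ for $k\ge1$, by induction. By monotonicity, $q(u)\le\omega(u)\le Cu^{-3}$. The bounds on $X$ and $Z$ follow from their definitions as sums.

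For the last term, let $\delta=e^{-u}$ be small and discard the event $|Z|\ge\delta^{-1/3}$. Then $|v\hat W|\le\delta$ implies $|v_1+v_2Z|\le2\delta^{2/3}$. This forces $|v_2|\ge\delta^{1/3}/2$, so $Z$ lies within $4\delta^{1/3}$ of $-v_1/v_2$. The bound on $\omega$ applies.
\end{proof}

We can now introduce the random scales.

\begin{lem}\label{scale}
Let $v$ be a row vector with $0<|v|\le L$, and let $\tau=\min\{k\ge0:|vS_k|\ge L\}$. Then $\tau<\infty$ almost surely, and
\[
\PP[|vS_\tau|>e^AL]\le CA^{-2}\qquad(A\ge1).
\]
\end{lem}

\begin{proof}
For a unit row vector $v'$, the identity $W=S_k(W_{y_k})$ gives
\[
|v'S_k|\ge|v'\hat W|\,|S_k\hat W_{y_k}|\ge|v'\hat W|\,\|S_k\|\,|v''\hat W_{y_k}|,
\]
where $v''$ is a unit row vector determined by $S_k$. For small $c>0$, Lemma \ref{svw} gives $\|S_k\|\ge e^{3ck}$ outside an event of probability $Ce^{-ck}$. By Lemma \ref{tails}, the other two factors exceed $e^{-ck}$ outside an event of probability $Ck^{-3}$. Thus
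\[
\PP[|v'S_k|\le e^{ck}]\le Ck^{-3}.
\]
In particular $\tau$ is finite. By the Markov property at the first visit, the expected number of $k$ with $|vS_k|\in[r,er]$ is bounded uniformly in $r$ and $v$. Decomposing according to the value of $|vS_{\tau-1}|$, we find
\[
\PP[|vS_\tau|>e^AL]\le C\sum_{j\ge0}\PP[\|g_X\|\ge e^{A+j}]\le CA^{-2}.\qedhere
\]
\end{proof}

\section{Lemmas}\label{sec:lem}

We show that the randomness of a whole branch can do the work of a regular single-site distribution. Two earlier ideas are related. Stopping a matrix product at the scale of a Fourier variable is used in \cite{Li}, and in \cite{Bo} many small Bernoulli contributions produce a continuous effective potential. Here the contributions come from many rays of the tree.

\begin{lem}\label{phase}
There is $c>0$ such that, if $h\in SL(2,\R)$ has bottom row $v$ and $\alpha\in\R$ satisfies $|\alpha|\ge|v|^2$, then $|\E e^{i\alpha h(W)}|\le1-c$.
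\end{lem}

\begin{proof}
Apply Lemma \ref{scale} with $L=|\alpha|^{1/2}$. For a fixed large $A$, the vector $\tilde v=vS_\tau/L$ satisfies $1\le|\tilde v|\le e^A$ with probability at least $\frac12$. By \eqref{stop}, it suffices to fix such an $S_\tau$ and bound $|\E e^{iF(W')}|$ away from $1$, where $F(w)=\alpha\,(hS_\tau)(w)$. For an independent copy $W''$ of $W'$, \eqref{diff} gives
\[
|F(W')-F(W'')|=\frac{|\hat W'\wedge\hat W''|}{|\tilde v\hat W'|\,|\tilde v\hat W''|}.
\]
By Lemma \ref{tails}, there is a constant $\delta_0\in(0,1)$ with $\PP[|\tilde v\hat W'|\ge\delta_0]\ge\frac12$. Hence some arc $\mathcal I$ of the projective line, of angle at most $\delta_0^2$, satisfies
\[
\PP[\hat W'\in\mathcal I,\ |\tilde v\hat W'|\ge\delta_0]\ge p_0:=\delta_0^2/10 .
\]
The same lemma provides $\delta_1>0$ with $\PP[|\hat W''\wedge\hat w|\le\delta_1]\le p_0/2$ for all $w$. Therefore $\delta_1e^{-2A}\le|F(W')-F(W'')|\le1$ with probability at least $p_0^2/2$. The conclusion follows from
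\[
1-|\E e^{iF(W')}|^2=\E\big[1-\cos(F(W')-F(W''))\big].\qedhere
\]
\end{proof}

\begin{lem}\label{fourier}
The function $\zeta(t)=\E e^{itW}$ tends to $0$ as $|t|\to\infty$, uniformly over tame $z$.
\end{lem}

\begin{proof}
We may take $t\ge1$. Fix $m\in\mathbb N$ and $b>1$. By \eqref{real}, $W=\Phi((W_x)_{|x|=m})$ for a rational function $\Phi$ determined by the $U_y$ with $|y|<m$.

From each vertex $x$ of depth $m$, follow a ray and stop it as in Lemma \ref{scale}, with $v=(0,1)$ and $L=t^{1/3}$. This gives $W_x=h_x(W_x')$. Take further independent variables $W_x''\sim\mu_z$ and put $w_x=h_x(W_x'')$. Let $\mathcal F$ be generated by the $U_y$ with $|y|<m$, the $h_x$ and the $W_x''$. Given $\mathcal F$, the $W_x'$ are independent with law $\mu_z$.

Run the recursion \eqref{real} towards the root from $w=(w_x)$. Let $\mathcal A\in\mathcal F$ be the event that all the resulting values have modulus in $[1/b,b]$. Each value has law $\mu_z$, so by Lemma \ref{tails}, $\PP[\mathcal A^c]\to0$ as $b\to\infty$, uniformly in $t$ and $z$. The derivative $\partial_x\Phi(w)$ is the product of the squared values at the $m$ ancestors of $x$. On $\mathcal A$ it is at least $b^{-2m}$, and the second derivatives of $\Phi$ are bounded by $C(m,b)$ within distance $c(m,b)$ of $w$.

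Let $v_x$ be the bottom row of $h_x$. By Lemmas \ref{tails} and \ref{scale}, with probability $1-o(1)$ as $t\to\infty$, every $x$ satisfies
\[
t^{1/3}\le|v_x|\le t^{2/5},\qquad |v_x\hat W_x'|,\ |v_x\hat W_x''|\ge t^{-1/30}|v_x| .
\]
In that case $|W_x-w_x|\le t^{-3/5}$ by \eqref{diff}. If $\mathcal A$ also holds, Taylor's formula gives
\[
tW=t\Phi(w)+\sum_{|x|=m}\alpha_x\big(h_x(W_x')-w_x\big)+O(t^{-1/5}),
\qquad\alpha_x=t\,\partial_x\Phi(w).
\]
So, at a cost $o(1)$ in $\zeta(t)$, we may use this linearized phase on the whole $\mathcal F$-measurable event $\mathcal A\cap\{\max_x|v_x|\le t^{2/5}\}$. There $|\alpha_x|\ge|v_x|^2$ for large $t$. The conditional expectation given $\mathcal F$ factors over $x$, and Lemma \ref{phase} yields
\[
|\zeta(t)|\le(1-c)^{K^m}+\PP[\mathcal A^c]+o(1).
\]
All errors are uniform in $z$. Let $t\to\infty$, then $b\to\infty$, then $m\to\infty$.
\end{proof}

\begin{lem}\label{dens}
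The densities $f_W,f_Z,f_X$ are bounded by $C/(1+y^2)$ at every $y\in\R$.
\end{lem}

\begin{proof}
Put $m=\|f_Z\|_\infty$, which is finite because $\eta>0$. We have $f_W(w)=w^{-2}f_Z(1/w)\le m/w^2$, and the density of $\eta\xi$ is at most $1/w^2$. If
\[
Z=V-E-\eta\xi-W_1-\dots-W_K
\]
equals $y$ with $|y|\ge2(M+|E|)$, then one of the last $K+1$ terms has modulus at least $|y|/(2K+2)$. Using the density of that term in the convolution, and the bound $m$ for the remaining $y$, we get
\begin{equation}\label{ytwo}
\|f_W\|_\infty=\sup_yy^2f_Z(y)\le C(1+m).
\end{equation}
Thus $N=\|f_W\|_2^2$ is finite. Since $K\ge2$, we also have $m\le\|f_W*f_W\|_\infty\le N$. A change of variables and \eqref{ytwo} give, for any $R>0$,
\[
N=\int y^2f_Z(y)^2\,dy\le R^2\|f_Z\|_2^2+C(1+N)\,\PP[|Z|>R].
\]
Use Lemma \ref{tails} to fix $R$ with $C\,\PP[|Z|>R]\le\frac14$. Use Lemma \ref{fourier} to fix $t_0$ with $|\zeta(t)|\le1/(2R)$ for $|t|\ge t_0$. By Plancherel's theorem,
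\[
\|f_Z\|_2^2\le\frac1{2\pi}\int|\zeta|^4\le\frac{t_0}\pi+\frac N{4R^2}.
\]
It follows that $N\le2R^2t_0/\pi+\frac12$. This bounds $m$, and \eqref{ytwo} gives the assertions for $Z$ and $W$. Finally, $X$ contains at least one summand $-W_i$, so $f_X$ is bounded. Its decay follows as for $f_Z$.
\end{proof}

The following is our version of the independence step in \cite{JZ,Ra}.

\begin{lem}\label{avg}
Let $I$ be open, and suppose that $E+i\eta$ is tame for all $E\in I$ and $0<\eta\le\eta_0$. If $\Psi\ge0$ is a measurable function of $E$ and of the potential on a single branch at $0$, then
\[
\E\int_I\Psi\,d\sigma_0\le C\,\E\int_I\Psi\,dE.
\]
\end{lem}

\begin{proof}
Freeze the potential on that branch, say branch $i$, and let $\E'$ average over the remaining sites. The density of $\Cau(w)$ at zero is $\pi^{-1}\im(-1/w)$. By \eqref{root}, $\pi^{-1}\E'\im G^\B(0,0;z)$ is therefore the value at zero of the density of the sum of $-Z$ and an independent $\Cau(\Gamma_i(z))$ variable. This is at most $\|f_Z\|_\infty\le C$. Letting $\eta\downarrow0$ shows that $\E'\sigma_0\le C\,dE$ on $I$, whatever the frozen potential. Now integrate $\Psi$ and average over the branch.
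\end{proof}

\section{Spectral Localization}\label{sec:pp}

\begin{proof}[Proof of Theorem \ref{pp}]
The case $n=0$ of \eqref{FM} gives
\[
q(u)\le C\,\E\min(1,e^{-u}|\Gamma(z)|)\le CC_0e^{-su}.
\]
Hence Lemma \ref{avg} applies once $u_0$ is large enough. We now follow the argument of Simon and Wolff \cite{SW}, one branch at a time. Put
\[
Y_i(E)=\lim_{\eta\downarrow0}\sum_x|G_i(o_i,x;E+i\eta)|^2,
\qquad\mathcal N_i=\{E\in I:Y_i(E)=\infty\}.
\]
The limit is monotone, by the spectral theorem. By \eqref{FM}, $\E\,Y_i(E)^{s/2}\le C_0/(1-\theta)$ for $E\in I$. Thus $\mathcal N_i$ almost surely has Lebesgue measure zero. Since $\mathcal N_i$ depends only on branch $i$, Lemma \ref{avg} gives
\begin{equation}\label{null}
\sigma_0\Big(\bigcup_i\mathcal N_i\Big)=0\quad\text{almost surely.}
\end{equation}

Let $E\in I$ lie outside this union. By dominated convergence,
\[
\Gamma_i(E+i\eta)=\Gamma_i(E)+i\eta Y_i(E)+o(\eta)
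\]
with $\Gamma_i(E)$ real. Put $r=V_0-E-\sum_i\Gamma_i(E)$ and $Y=1+\sum_iY_i(E)$. Then \eqref{root} becomes
\[
G^\B(0,0;E+i\eta)=\big(r-i\eta Y+o(\eta)\big)^{-1}.
\]
If $r\ne0$, the imaginary part tends to zero, and the set of such energies has $\sigma_0$-measure zero. If $r=0$, then $\sigma_0(\{E\})=1/Y>0$. So the restriction of $\sigma_0$ to $I$ is carried by its atoms. By homogeneity, the same holds almost surely at every vertex.
\end{proof}

\section{Exponential Dynamical Localization}\label{sec:edl}

\begin{proof}[Proof of Theorem \ref{edl}]
Let $P_E$ be the eigenprojection at $E$, and put
\[
Q(x,y)=\sum_{E\in I}|\langle\delta_x,P_E\delta_y\rangle|.
\]
By Theorem \ref{pp}, this bounds $\sup_t|\langle\delta_x,P_Ie^{-itH}\delta_y\rangle|$.

For $x$ in branch $i$, let $\gamma_{0,x}(E)=G_i(o_i,x;E+i0)$ when $E\notin\mathcal N_i$, and set it to zero otherwise. The limit exists because $Y_i(E)<\infty$. Define $\gamma_{x,0}$ in the same way with the two vertices exchanged. Suppose $E\in I$ and $\langle\delta_0,P_E\delta_x\rangle\ne0$. Then $E$ is an atom of both $\sigma_0$ and $\sigma_x$. By \eqref{null} and \eqref{root}, applied at both vertices,
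\[
\langle\delta_0,P_E\delta_x\rangle=\sigma_0(\{E\})\gamma_{0,x}(E)=\sigma_x(\{E\})\gamma_{x,0}(E).
\]
Cauchy--Schwarz gives $|\gamma_{0,x}(E)\gamma_{x,0}(E)|\le1$, so one of these two factors has modulus at most one. Consequently
\[
Q(0,x)\le\int_I|\gamma_{0,x}|^s\,d\sigma_0+\int_I|\gamma_{x,0}|^s\,d\sigma_x .
\]
The two integrals have the same law, and $\gamma_{0,x}$ depends on one branch only. Lemma \ref{avg}, Fatou's lemma and \eqref{FM} give, for $n\ge1$,
\[
\sum_{d(0,x)=n}\E\,Q(0,x)\le C\sum_{d(0,x)=n}\int_I\E|\gamma_{0,x}(E)|^s\,dE\le C(K+1)|I|\,C_0\,\theta^{n-1}.
\]
This proves EDL.

It also shows that, almost surely, $\sum_xe^{c\,d(0,x)}Q(y,x)<\infty$ for all $y$ and all $c<\alpha$. The vectors $P_E\delta_y$ therefore have the required decay. They span a dense subspace of each eigenspace, and the Gram--Schmidt process preserves the decay.
\end{proof}

\section{Spectral Edges and Strong Disorder}\label{sec:ex}

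It remains to verify \eqref{FM}. We use a finite-length criterion of the kind introduced in \cite{ASFH}. Let $D_n$ be the determinant of the tridiagonal matrix with diagonal $X_1,\dots,X_n$ and off-diagonal entries $-1$. Put $a_n=\E|D_n|^{-s}$, with $a_0=1$.

\begin{lem}\label{crit}
For $s\in(0,1)$ there is $C_s\ge1$ such that, for all tame $z$ and all $n,m\ge0$,
\[
\E|G(o,x;z)|^s\le C_sa_{|x|},\qquad
a_{n+m+1}\le C_sa_na_m,\qquad
a_{n+2}\le C_s\beta^{s\lfloor n/2\rfloor}.
\]
\end{lem}

\begin{proof}
Lemma \ref{dens} gives, for real $(b,b')\ne(0,0)$,
\begin{equation}\label{lin}
\E|bX+b'|^{-s}\le C(b^2+b'^2)^{-s/2},
\end{equation}
and the same bound holds for $Z$.

Let $|x|=n$. By \eqref{rec}, $1/G(o,x;z)$ is a tridiagonal determinant of size $n+1$ whose diagonal entries $d_k$ are independent and lie in the lower half-plane. Replace the entries one at a time by real variables, giving $-d_k$ the law $\Cau(-d_k)$. At each step the determinant is an affine function of the entry being replaced. By Hurwitz's theorem, this function either vanishes identically or has no zero in the open lower half-plane. So the replacement preserves the mean of $\log|\det|$, and by Jensen's inequality it can only increase the mean of $|\det|^{-s}$. The final entries are $n$ copies of $X$ and one of $Z$, all independent. Integrating the last entry proves the first bound.

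For the second, $D_{n+m+1}$ is affine in $X_{n+1}$, with slope the product of independent copies of $D_n$ and $D_m$. Apply \eqref{lin}.

For the third, write
\[
D_{n+2}=(-1,X_1)\,T\,(1,X_{n+2})^T,\qquad T=g_{X_2}\cdots g_{X_{n+1}}.
\]
Integrating the two end variables with \eqref{lin} gives $a_{n+2}\le C\,\E\|T\|^{-s}$. Now use Jensen's inequality and Lemma \ref{svw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
For real $E\le E_0$, consider \eqref{rec} on $\T$ truncated at depth $n$. By induction from the leaves, all values lie in $(0,1/\sqrt K]$, and they increase with both $n$ and $E$. Their limits define $\Gamma_x(E_0)$ and $G(o,x;E_0)$, and
\[
\Gamma_x(E_0)\le\big(V_x-v_-+\sqrt K\big)^{-1}.
\]
Thus \eqref{edge} implies exponential decay of $\sum_{|x|=n}\E\,G(o,x;E_0)$. Assume this decay. By Jensen's inequality, we may fix $s<1$ so close to $1$ that
\begin{equation}\label{atedge}
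\sum_{|x|=n}\E\,G(o,x;E_0)^s\longrightarrow0 .
\end{equation}
Fix an admissible $u_0$ for the interval $(E_0-1,E_0+1)$.

\emph{Step 1: if $z\to E_0$ through tame points, then $\mu_z$ converges weakly to the law of $\Gamma(E_0)$.} Let $R_n$ be the inverse of the operator with potential $U$ on $\{|x|\le n\}$. Let $\tilde R$ be the inverse of the operator on $\{|x|\le n+1\}$ with the same potential at depths up to $n$, and with potential $1/W_x$ at depth $n+1$. By \eqref{real}, $W=\tilde R(o,o)$. Writing $x^-$ for the parent of $x$, the resolvent identity gives
\[
W-R_n(o,o)=\sum_{|x|=|y|=n+1}R_n(o,x^-)\,\tilde R(x,y)\,R_n(y^-,o).
\]
We use the a priori bound of \cite{AM,ASFH}. It states that if the diagonal entries at $x,y$ of a real symmetric matrix are independent with densities at most $C$, and all other entries are fixed, then the $s$th absolute moment of the $(x,y)$ entry of the inverse is bounded in terms of $s$ and $C$ alone. It applies here by Lemma \ref{dens}, and yields
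\[
\E\big[\,|W-R_n(o,o)|^s\bigm|(U_x)_{|x|\le n}\big]\le C\Big(\sum_{|x|=n}|R_n(o,x)|^s\Big)^2,
\]
with $C$ independent of $n$ and of the tame point $z$.

As $z\to E_0$, $R_n$ converges to the truncated Green's function at $E_0$. Its $(o,x)$ entry lies between $0$ and $G(o,x;E_0)$, and its $(o,o)$ entry tends to $\Gamma(E_0)$ as $n\to\infty$. So, by \eqref{atedge}, the right side tends to zero in probability if we first let $z\to E_0$ and then $n\to\infty$. This proves the claim.

\emph{Step 2: every $z$ near $E_0$ is tame.} Since $0<\Gamma(E_0)\le1$, Step 1 provides $\delta\in(0,1)$ such that every tame point of the half-disc
\[
\mathcal D=\{z:|z-E_0|<\delta,\ \im z>0\}
\]
satisfies the stronger bound $q(u_0)\le\frac12u_0^{-4}$. The quantity $q(u_0)$ is continuous in $z$ on the upper half-plane. The tame points are therefore both open and closed in $\mathcal D$. They include $E_0-\delta/2+i\eta$ for small $\eta$, because $\Gamma(E_0-\delta/2)\in(0,1]$. Since $\mathcal D$ is connected, all its points are tame.

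\emph{Step 3: exponential decay.} Define $a_n(E_0)$ by using $\eta=0$ and the law of $\Gamma(E_0)$ in the definition of $X$. For any $s'\in(s,1)$, Lemma \ref{crit} gives $\E|D_n|^{-s'}\le C_{s'}^n$ on $\mathcal D$. By uniform integrability and Step 1, $a_n\to a_n(E_0)$ as $z\to E_0$.

At $E_0$, the quantity $1/D_n$ is the Green's function from $o$ to a vertex $x$ of depth $n-1$, computed with one branch below $x$ removed. It is positive and, by monotonicity of the recursion, at most $G(o,x;E_0)$. Hence \eqref{atedge} allows us to fix $n$ such that
\[
C_sK^{n+1}a_n\le\tfrac12
\]
for all $z\in\mathcal D$ close enough to $E_0$. For $k=j(n+1)+r$ with $0\le r\le n$, Lemma \ref{crit} then gives $K^ka_k\le2^{-j}(KC_s)^r$. Together with the first bound of that lemma, this proves \eqref{FM} on a neighborhood of $E_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
The interval $I=(-M-K-2,\,M+K+2)$ contains the spectrum. If $c_K$ is small, then $\beta\le2\sqrt\kappa\le\frac12K^{-4}$. So $u_*$ can be chosen depending only on $K$, and there is an admissible $u_0\le C_K'\log M$. For every $z$, averaging over the potential at the root gives
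\[
q(u_0)\le\PP[|Z|\le1]\le\kappa\le u_0^{-4},
\]
after decreasing $c_K$ if necessary. Thus every $z$ with $E\in I$ and $0<\eta\le1$ is tame. Lemma \ref{crit} with $s=\frac12$ now yields
\[
\sum_{|x|=n}\E|G(o,x;z)|^{1/2}\le CK^n\big(\tfrac12K^{-4}\big)^{n/4}=C\,2^{-n/4},
\]
which is \eqref{FM}.
\end{proof}

\end{document}
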